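\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\usepackage[capitalise]{cleveref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\DP}{\mathsf{DP}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\Ex}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\sgn}{sgn}

\title{New Lower and Upper Bounds for Certified Shortcuts\\ and Tight Bounds for Certified Hopsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

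\begin{document}
\maketitle

\begin{abstract}
Haeupler, Roeyskoe and Zhang introduced certified shortcuts as a model of efficient shortcut constructions. They proved that certified shortcuts of size $\tilde O(m)$ sometimes have diameter $\tilde\Omega(n^{1/4})$. The best upper bound was $O(\sqrt n)$.

We improve both bounds. The lower bound rises to $\tilde\Omega(n^{1/3})$, and with it the depth lower bound for reachability algorithms in their model. It cannot rise to $\sqrt n$, because every DAG has a certified shortcut of size $\tilde O(n)$ and diameter $O(n^{0.499})$. For certified exact hopsets in undirected graphs we close the gap: the optimal hopbound at size $\tilde O(m)$ is $\tilde\Theta(\sqrt n)$.

The exact exponent for shortcuts remains open. We prove that finding it is equivalent to finding how many demand pairs admit reachability preservers of almost-linear size. Our upper bound uses this equivalence and a new power saving for tripod packing: a $2$-comparable subset of $[N]^3$ has at most $N^{1.99}$ elements.
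\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

Work-efficient parallel algorithms for directed reachability have two steps. They first add edges that lower the diameter without changing reachability. They then run a breadth-first search, whose depth is roughly the new diameter. On sparse graphs, the best depth obtained in this way is $n^{1/2+o(1)}$ \cite{JLS19}.

\begin{definition}
A \emph{shortcut} for a directed acyclic graph (DAG) $G=(V,E)$ is a set $H$ of pairs $(u,v)$ such that $u\ne v$ and $u$ reaches $v$. It has \emph{diameter} $D$ if every reachable pair is joined in $G\cup H$ by a path with at most $D$ edges.
\end{definition}

Shortcuts of size $\tilde O(n)$ and diameter $O(n^{1/3})$ always exist \cite{KP22a}, but no almost-linear-time construction of them is known. To explain this, Haeupler, Roeyskoe and Zhang \cite{HRZ26} proposed the following condition.

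\begin{definition}[\cite{HRZ26}]
A shortcut $H$ is \emph{certified} if each $(u,v)\in H$ has a witness $w\in V$ with $(u,w),(w,v)\in E\cup H$.
\end{definition}

They showed that the outputs of the efficient constructions known to them all extend to certified shortcuts of near-linear size. They also showed that on some DAGs with $n$ vertices and $m$ edges, certified shortcuts of size $\tilde O(m)$ have diameter $\tilde\Omega(n^{1/4})$. They identified this exponent as the apparent limit of existing techniques.

\subsection{Our Results}

Our first result improves the main theorem of \cite{HRZ26}.

\begin{theorem}
\label{thm:lb}
For every constant $C$ there is an infinite family of DAGs on which every certified shortcut of size at most $(m+n)\log^C n$ has diameter $\tilde\Omega(n^{1/3})$. For every sufficiently small constant $\epsilon>0$ there is such a family on which size at most $(m+n)n^\epsilon$ forces diameter $\Omega(n^{1/3-15\epsilon})$.
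\end{theorem}

In \cite{HRZ26}, an algorithm is called \emph{certified-shortcut-based} if it builds a shortcut by repeatedly traversing a path of the current graph and adding edges along it, and then runs a breadth-first search. After $t$ such steps, the shortcut is contained in a certified one of size $\tilde O(t)$ \cite[Lemma 1.7]{HRZ26}. This gives the following.

\begin{corollary}
Certified-shortcut-based reachability algorithms that use $\tilde O(m)$ work need depth $\tilde\Omega(n^{1/3})$.
\end{corollary}

\subsubsection{An Upper Bound Below the Square Root}

The natural next target is a lower bound of $n^{1/2-o(1)}$, which would prove \cite{JLS19} optimal in this model. We show that this lower bound is false.

\begin{theorem}
\label{thm:ub}
Every $n$-vertex DAG has a certified shortcut of size $O(n\log^5 n)$ and diameter $O(n^{200/401}\log^2 n)$, which is $O(n^{0.499})$.
\end{theorem}

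\subsubsection{Tight Bounds for Certified Hopsets}

Hopsets are the analogue of shortcuts for exact distances (see \cref{sec:prelim}). Here our bounds match up to logarithmic factors. The earlier lower bound at size $\tilde O(m)$ was $\tilde\Omega(n^{1/3})$ \cite{HRZ26}.

\begin{theorem}
\label{thm:hs}
Every $n$-vertex undirected graph with positive edge weights has a certified hopset of size $O(n\log^5 n)$ and hopbound $O(\sqrt n\log^2 n)$. For every constant $C$ there is an infinite family of unweighted undirected graphs on which every certified hopset of size at most $(m+n)\log^C n$ has hopbound $\tilde\Omega(\sqrt n)$.
\end{theorem}

\subsubsection{Reachability Preservers and Tripod Packings}

A \emph{reachability preserver} for a set of reachable pairs is a subgraph in which all these pairs remain reachable. Let $\RP(n,p)$ be the least number of edges that suffices for every $n$-vertex DAG and every set of at most $p$ pairs. This function determines the optimal exponent for certified shortcuts.

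\begin{theorem}
\label{thm:equiv}
Let $\delta\in[0,1]$. Each of the following statements holds for all $\epsilon>0$ and all $n\ge n_0(\epsilon)$ if and only if the other two do.
\begin{enumerate}
\item[(a)] $\RP(n,p)\le n^{1+\epsilon}+p\,n^{\delta+\epsilon}$ for all $p$.
\item[(b)] Every $n$-vertex DAG has a certified shortcut of size at most $n^{1+\epsilon}$ and diameter $n^{\delta+\epsilon}$.
\item[(c)] Every DAG with $n$ vertices and $m$ edges has a certified shortcut of size at most $(m+n)n^{\epsilon}$ and diameter $n^{\delta+\epsilon}$.
\end{enumerate}
\end{theorem}

Earlier bounds give $\RP(n,p)=O(n)$ only for $p=O(\sqrt n)$, which corresponds to $\delta=1/2$. We obtain \cref{thm:ub} by extending this range polynomially.

\begin{theorem}
\label{thm:rp}
For all $n$ and $p$, we have $\RP(n,p)\le 2n+36\,p^{401/201}$.
\end{theorem}

The proof reduces to a problem in extremal combinatorics. A set of triples is \emph{$2$-comparable} if, whenever two distinct triples agree in one coordinate, one of them is strictly larger than the other in both remaining coordinates. Finding the largest such subset of $[N]^3$ is Stein's tripod packing problem. To our knowledge, the following is the first polynomial improvement on the trivial bound $N^2$.

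\begin{theorem}
\label{thm:tripod}
Every $2$-comparable set $S\subseteq[N_1]\times[N_2]\times[N_3]$ satisfies $|S|\le(N_1N_2N_3)^{199/300}$. In particular, $|S|\le N^{1.99}$ for $S\subseteq[N]^3$.
\end{theorem}

\subsection{Prior Work}

\paragraph{Shortcuts.}
Lower bounds for unrestricted shortcuts began with Hesse \cite{Hes03} and were improved in \cite{HP21,LVWX22}. The current records are $\Omega(n^{1/4})$ at size $O(n)$ \cite{BH23,VXX24} and $\Omega(n^{2/9})$ at size $O(m)$ \cite{HXX25}. For certified shortcuts, \cite{HRZ26} proves $\tilde\Omega(n^{1/3})$ at size $\tilde O(n)$ and $\tilde\Omega(n^{1/4})$ at size $\tilde O(m)$. It also observes that the $O(\sqrt n)$-diameter shortcut of \cite{KP23} can be certified with $\tilde O(n)$ edges. Ashvinkumar et al.\ \cite{ABPS26} recently obtained depth below $\sqrt n$ on non-sparse graphs. The graphs in the first part of \cref{thm:lb} have $m=\tilde O(n)$, so the two results are consistent.

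\paragraph{Hopsets.}
Vertex sampling gives exact hopsets of size $\tilde O(n)$ and hopbound $O(\sqrt n)$ \cite{UY91}, which is essentially optimal for weighted graphs \cite{BH23}. However, certifying these hopsets can take $m^{1+\Omega(1)}$ edges \cite{HRZ26}, so they do not give the upper bound in \cref{thm:hs}.

\paragraph{Preservers and tripods.}
Abboud and Bodwin \cite{AB24} proved $\RP(n,p)=O(n+(np)^{2/3})$. Bodwin, Hoppenworth and Trabelsi \cite{BHT23} improved this to $O(n+n^{3/4}p^{1/2}+n^{5/8}p^{11/16})$ and characterized $\RP$ by bridge-free path systems. Such systems were recently used for communication lower bounds on computing shortcuts \cite{BS26}. Kogan and Parter \cite{KP22b} derive preservers from shortcuts and hopsets, and our reduction goes in the opposite direction. For tripods, the triangle removal lemma gives the upper bound $o(N^2)$ \cite{Tis07}, and Gowers and Long \cite{GL21} give the lower bound $\Omega(N^{1.546})$.

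\begin{table}[tp]
\centering
\begin{tabular}{l|c|c|c}
\hline
 & Size & Previous & This paper\\
\hline
Shortcuts, lower bound & $\tilde O(m)$ & $\tilde\Omega(n^{1/4})$ \cite{HRZ26} & $\tilde\Omega(n^{1/3})$\\
Shortcuts, upper bound & $\tilde O(n)$ & $O(n^{1/2})$ \cite{KP23,HRZ26} & $O(n^{0.499})$\\
\hline
Undirected hopsets, lower bound & $\tilde O(m)$ & $\tilde\Omega(n^{1/3})$ \cite{HRZ26} & $\tilde\Omega(n^{1/2})$\\
Undirected hopsets, upper bound & $\tilde O(n)$ & --- & $\tilde O(n^{1/2})$\\
\hline
\end{tabular}
\caption{Diameter and hopbound of certified shortcuts and hopsets.}
\end{table}

\subsection{Discussion}

\paragraph{Comparison of constructions.}
A lower bound at size $\tilde O(m)$ needs many critical paths through each edge. Earlier constructions arrange this by applying an alternation product to the whole graph, which adds a long dimension to the underlying grid. We confine the alternation product to a gadget of polylogarithmic size and substitute that gadget for every vertex of a deep graph. This substitution is the obstacle product of Abboud and Bodwin \cite{AB17}. It is also used in \cite[Appendix B.2]{HRZ26}, with a three-layer outer graph and a large gadget, to bound the certification cost of particular constructions.

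\paragraph{What remains open.}
We do not determine the exponent for shortcuts. It lies in $[1/3,200/401]$, and we have not optimized the upper end. Tripods alone cannot bring it down to $1/3$ through our argument, since that would need the exponent $3/2$ in \cref{thm:rp}, and this exponent is at least $1.546$. To see this, take the $2$-comparable set $S\subseteq[N]^3$ of \cite{GL21}. The at most $3N$ classes of triples sharing a coordinate value, each in increasing order, form edge-disjoint unique paths in their union. Hence $\RP(|S|,3N)\ge3|S|-3N$.

Our upper bounds are existence statements. They rule out a $\sqrt n$ lower bound based on certification alone, but they do not give a fast algorithm.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Notation.}
We write $[n]=\{1,\dots,n\}$, and $|P|$ for the number of edges of a path $P$. The notations $\tilde O$ and $\tilde\Omega$ hide powers of $\log n$.

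\paragraph{Hopsets and distance preservers.}
Let $G$ be undirected with positive weights. A \emph{hopset} is a set $H$ of weighted edges whose addition changes no distance. It has \emph{hopbound} $D$ if every connected pair has a shortest path in $G\cup H$ with at most $D$ edges. It is \emph{certified} if each $(u,v)\in H$ has a witness $w$ with $(u,w),(w,v)\in E\cup H$ whose weights add up to the weight of $(u,v)$.

Let $\DP(n,p)$ be the least number such that, in every such $n$-vertex graph, the distances of any $p$ pairs are preserved by a subgraph with at most that many edges.

\begin{lemma}[\cite{CE06}]
\label{lem:ce}
$\DP(n,p)=O(n+p\sqrt n)$.
\end{lemma}

\paragraph{Certification.}
A path in a DAG is \emph{critical} if it is the only path between its endpoints. In an undirected graph, it is critical if it is the only shortest path between them. The next lemma is the counting argument of \cite[Lemmas 2.4 and 2.5]{HRZ26}, stated for paths of unequal lengths.

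\begin{lemma}
\label{lem:size}
Let $\cP$ be a family of critical paths in a DAG or an unweighted undirected graph, no two of which share two consecutive edges. Every certified shortcut of diameter $D$, respectively certified hopset of hopbound $D$, has size at least $\sum_{P\in\cP}(|P|-D)$.
\end{lemma}

\begin{proof}
Fix $P\in\cP$. Take a path in $G\cup H$ between its endpoints with at most $D$ edges, and let it be a shortest path in the hopset case. While it has an edge outside $E$, replace that edge by its two certifying edges. Each step gives a path of the same kind with one more edge. The process therefore stops, and it stops at $P$ because $P$ is critical.

The replaced edges are at least $|P|-D$ distinct members of $H$. Each joins two vertices that are at least two edges apart on $P$. If an edge were replaced for two critical paths, they would coincide between its endpoints and so share two consecutive edges.
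\end{proof}

\paragraph{Line systems.}
A \emph{line system} consists of finitely many \emph{points} and \emph{lines}. Each line is a nonempty sequence of distinct points, and two different lines share at most one point. We write $\#\ell$ for the number of points of $\ell$. The \emph{graph} of the system has an edge from each point of a line to the next point of that line.

The system is \emph{bridge-free} if its graph is a DAG in which every line is a critical path. In that case we write $u\preceq v$ when $u$ reaches $v$. Lines are then convex:
\begin{equation}
\label{eq:convex}
a\preceq u\preceq v\ \text{ and }\ a,v\in\ell\qquad\Longrightarrow\qquad u\in\ell .
\end{equation}
The following variant of the independence lemma of \cite{BHT23} is proved in \cref{app:extract}.

\begin{lemma}
\label{lem:extract}
Let $N,\Delta$ be positive integers with $\Delta N\le\RP(n,p)-(\Delta-1)n$. Then there is a bridge-free system with at most $p$ lines and exactly $N$ points, each of which lies on exactly $\Delta$ lines.
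\end{lemma}

\section{Lower Bounds for Certified Shortcuts and Hopsets}
\label{sec:lb}

Throughout this section, $k\ge2$ is an integer and $\Delta=k^{12}$. We use the following fact repeatedly:
\begin{equation}
\label{eq:parabola}
\sum_{i=1}^t a_i=ta\ \text{ and }\ \sum_{i=1}^t a_i^2=ta^2\qquad\Longrightarrow\qquad a_1=\dots=a_t=a .
\end{equation}
It holds because the two hypotheses give $\sum_i(a_i-a)^2=0$. Our gadget is a small instance of Hesse's alternation product \cite{Hes03}.

\begin{lemma}
\label{lem:gadget}
There is a DAG $\Gamma$ with layers $0,\dots,2k$, with $\Theta(k^{11})$ vertices and $O(k^{12})$ edges, in which every edge goes from one layer to the next. It has $\Delta$ critical paths from layer $0$ to layer $2k$, no two of which share two consecutive edges.
\end{lemma}

\begin{proof}
Each layer is a copy of $[2k^2]\times[2k^3]\times[2k^2]\times[2k^3]$. An edge leaving an even layer adds a vector $(a,a^2,0,0)$ with $a\in[k]$. An edge leaving an odd layer adds a vector $(0,0,b,b^2)$ with $b\in[k]$. We include all such edges that stay in the box.

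For every starting vertex in $[k^2]\times[k^3]\times[k^2]\times[k^3]$ and every $(a,b)\in[k]^2$, take the path that always uses these values of $a$ and $b$. This gives $k^{12}$ paths, all inside the box. Each is critical by \eqref{eq:parabola}. Two consecutive edges determine $a$ and $b$, and hence the whole path.
\end{proof}

Now take a line system with $N$ points, each on at most $\Delta$ lines. Its \emph{product} with $\Gamma$ is built as follows.
\begin{itemize}
\item For each point $v$, take a copy $\Gamma^v$ of $\Gamma$. Give each line $\ell$ through $v$ its own path $P^v_\ell$ from among the $\Delta$ critical paths of $\Gamma^v$.
\item Whenever $v$ directly follows $u$ on $\ell$, add a \emph{connector} edge from the last vertex of $P^u_\ell$ to the first vertex of $P^v_\ell$.
\end{itemize}
The product has $n=\Theta(Nk^{11})$ vertices and $m=O(Nk^{12})=O(nk)$ edges.

Each line $\ell$ gives a path $\hat\ell$, formed by the paths $P_\ell^v$ and the connectors of $\ell$, with $|\hat\ell|\ge2k\cdot\#\ell$. Every connector belongs to only one line, since two lines share at most one point. Together with \cref{lem:gadget}, this shows that no two paths $\hat\ell$ share two consecutive edges.

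Suppose the system has $p$ lines and $I=\sum_\ell\#\ell$ incidences. If all the paths $\hat\ell$ are critical, then by \cref{lem:size} every certified shortcut or hopset $H$ with diameter or hopbound $D$ satisfies
\begin{equation}
\label{eq:product}
|H|\ge 2kI-pD .
\end{equation}

\subsection{Shortcuts}

\begin{lemma}
\label{lem:product}
If the line system is bridge-free, then its product with $\Gamma$ is a DAG and every path $\hat\ell$ is critical.
\end{lemma}

\begin{proof}
The product is acyclic because $\Gamma$ and the graph of the system are. Consider a path between the endpoints of $\hat\ell$. The copies of $\Gamma$ that it visits form a path between the endpoints of $\ell$ in the graph of the system, and this must be $\ell$ itself. So the path uses exactly the connectors of $\ell$. Inside $\Gamma^v$ it joins the endpoints of the critical path $P^v_\ell$, and hence follows $P^v_\ell$.
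\end{proof}

\begin{lemma}
\label{lem:lb-sc}
For all integers $k,L\ge2$ there is a DAG with $n=\Theta(L^3k^{47})$ vertices and $m=O(nk)$ edges on which every certified shortcut of diameter $kL$ has size $\Omega(nk^2)$.
\end{lemma}

\begin{proof}
We use the standard layered grid \cite{Hes03,HP21}. The points are $[L]\times[2L\Delta]\times[2L\Delta^2]$, so $N=4L^3\Delta^3$. For each $(x,y,a)\in[L\Delta]\times[L\Delta^2]\times[\Delta]$ there is a line with points
\[
(i,\;x+ia,\;y+ia^2),\qquad i=1,\dots,L .
\]
Two points of a line determine the line. Each point lies on at most one line for each value of $a$. The system is bridge-free by \eqref{eq:parabola}.

There are $p=L^2\Delta^4$ lines and $I=pL=N\Delta/4$ incidences. By \cref{lem:product} and \eqref{eq:product} with $D=kL$, every certified shortcut of diameter $kL$ for the product has size at least $kI=Nk^{13}/4=\Omega(nk^2)$.
\end{proof}

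\begin{proof}[Proof of \cref{thm:lb}]
In \cref{lem:lb-sc} we have $kL=\Theta(n^{1/3}/k^{44/3})$ and $nk^2=\Omega(k(m+n))$. For the first statement, take $k=\lceil\log^{C+1}L\rceil$ and let $L$ grow. For the second, choose $k$ and $L$ so that $k=\Theta(n^{45\epsilon/44})$.
\end{proof}

\subsection{Hopsets}

For hopsets the outer system needs no layers, which saves a dimension. However, an undirected path can leave a gadget without crossing it. We exclude such detours by making all lines nearly parallel.

\begin{lemma}
\label{lem:lb-hs}
For all integers $k,L\ge2$ there is an unweighted undirected graph with $n=\Theta(L^2k^{48})$ vertices and $m=O(nk)$ edges on which every certified hopset of hopbound $kL$ has size $\Omega(nk^2)$.
\end{lemma}

\begin{proof}
Let $M=(2k+1)\Delta^2$, and let $\bv_a=(a,M-a^2)$ for $a\in[\Delta]$. The points are $[2L\Delta]\times[LM]$, so $N=2L^2\Delta M$. For each $(x,y,a)\in[L\Delta]\times[M-\Delta^2]\times[\Delta]$ there is a line of \emph{direction} $a$ with points $(x,y)+i\bv_a$ for $0\le i<L$.

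Lines of the same direction are disjoint, because their starting values of $y$ differ by less than $M-a^2$. Lines of different directions are not parallel, so they share at most one point. We thus have a line system with at most $\Delta$ lines through each point. It has $p=2kL\Delta^4$ lines and $I=pL\ge N\Delta/3$ incidences.

Form the product with $\Gamma$ and forget the edge directions. Fix a line $\ell$ of direction $a$. To show that $\hat\ell$ is critical, give each vertex in layer $i$ of $\Gamma^{(x,y)}$ the potential
\[
\Psi=(2k+1)\,\frac{2ax+y}{M+a^2}+i .
\]
Traversing a gadget edge forwards increases $\Psi$ by $1$. Traversing a connector of direction $b$ forwards increases it by
\[
(2k+1)\,\frac{2ab+M-b^2}{M+a^2}-2k\;=\;1-\frac{(2k+1)(a-b)^2}{M+a^2}\;\in\;(0,1].
\]
So no step increases $\Psi$ by more than $1$. Equality holds exactly for forward gadget edges and forward connectors of direction $a$.

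Every step of $\hat\ell$ attains equality. Hence so does every step of any path with the same endpoints and at most as many edges. At most one connector of direction $a$ leaves each gadget, so such a path uses exactly the connectors of $\ell$. It moves forwards inside the gadgets, and so equals $\hat\ell$ by \cref{lem:gadget}.

Now \eqref{eq:product} with $D=kL$ gives size at least $kI\ge Nk^{13}/3=\Omega(nk^2)$.
\end{proof}

Here $kL=\Theta(\sqrt n/k^{23})$. Taking $k=\lceil\log^{C+1}L\rceil$ proves the lower bound in \cref{thm:hs}.

\section{Upper Bounds for Certified Shortcuts and Hopsets}
\label{sec:ub}

The upper bounds rest on the following reduction, which we prove in \cref{sec:reduction}.

\begin{lemma}
\label{lem:reduction}
Let $n\ge2$ and $K,D\ge1$. If $\RP(n,p)\le K+pD$ for all $p$, then every $n$-vertex DAG has a certified shortcut of size $O(K\log^5n)$ and diameter $O(D\log^2n)$. The same holds with $\DP$ in place of $\RP$, for certified hopsets in undirected graphs with positive weights.
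\end{lemma}

Together with \cref{lem:ce}, this gives the upper bound in \cref{thm:hs}. For shortcuts we also need \cref{thm:rp}, which is proved in \cref{sec:rp,sec:tripod}.

\begin{proof}[Proof of \cref{thm:ub}]
Let $p_0=\lfloor n^{201/401}\rfloor$. By \cref{thm:rp}, $\RP(n,p_0)\le38n$. Splitting the demand pairs into groups of size at most $p_0$ gives
\[
\RP(n,p)\le38n\lceil p/p_0\rceil\le38n+76\,p\,n^{200/401}.
\]
Now apply \cref{lem:reduction}.
\end{proof}

\subsection{From Preservers to Certified Shortcuts and Hopsets}
\label{sec:reduction}

We treat both settings together. In a DAG, a \emph{link} is a reachable pair of distinct vertices, and a \emph{route} is a path made of links. In an undirected graph, a link is an unordered connected pair of distinct vertices, weighted by their distance. A route is then a path made of links whose weight equals the distance between its endpoints. In this second setting we ignore edges that are heavier than the distance between their endpoints, so that every edge is a link.

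Replacing part of a route by another route with the same endpoints gives a route. Under the hypothesis of \cref{lem:reduction}, the union of any $p$ routes has a subset of at most $K+pD$ links that still contains a route for each of the $p$ endpoint pairs.

The next lemma shows that a few routes serve most of the others. Its proof is a leave-one-out argument, in the style of the sampling lemma of \cite{GW01}.

\begin{lemma}
\label{lem:sample}
Assume the hypothesis of \cref{lem:reduction}. Let $\cR$ be a nonempty finite family of routes and let $M\ge16D$. Then there are at most $16K/M$ routes in $\cR$ whose union $A$ has the following property. For at least half of the routes $R\in\cR$, the set $A\cup R$ contains a route with the same endpoints as $R$ and at most $M/2$ links outside $A$.
\end{lemma}

\begin{proof}
Let $p=\lfloor16K/M\rfloor$. Draw $R_0,\dots,R_p$ from $\cR$ independently and uniformly, and put $A_i=\bigcup_{j\ne i}R_j$. Let $x_i$ be the least number of links outside $A_i$ on a route in $A_i\cup R_i$ with the endpoints of $R_i$.

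Some set $B\subseteq\bigcup_jR_j$ of at most $K+(p+1)D$ links contains a route for each of the $p+1$ endpoint pairs. Hence $x_i\le|B\setminus A_i|$. The sets $B\setminus A_i$ are pairwise disjoint, because a link in $B\setminus A_i$ lies on $R_i$ and on no other $R_j$. So $\sum_ix_i\le|B|$, and by symmetry
\[
\Ex x_0\le\frac K{p+1}+D\le\frac M8 .
\]
Fix $R_1,\dots,R_p$ so that the conditional expectation of $x_0$ is at most $M/8$, and take $A=A_0$. Markov's inequality gives $\Pr[x_0>M/2]\le1/4$.
\end{proof}

Rerouting can make a path much longer. We control this by moving the routes onto smaller and smaller sets of vertices.

\begin{proof}[Proof of \cref{lem:reduction}]
Put $\lambda=\lceil3\log_2n\rceil+2$ and $c=(16D+2)\lambda$. We construct sets $V=V_0\supseteq V_1\supseteq\cdots$ with $|V_{j+1}|\le\frac34|V_j|$, while adding edges to a certified set $H$. We maintain the following invariant.
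\begin{quote}
After phase $j$, every link $\pi$ has a route $P_\pi$ between its endpoints that consists of edges of $G\cup H$ and has at most $jc$ vertices outside $V_j$.
\end{quote}
This holds for $j=0$ with $H=\emptyset$. After $J=O(\log n)$ phases the set $V_J$ is empty, so the diameter or hopbound is at most $Jc=O(D\log^2n)$. It remains to describe phase $j+1$ and to bound its cost.

\paragraph{Cutting the routes.}
Keep each vertex of $V_j$ independently with probability $1/2$ to form $V_{j+1}$. By Markov's inequality, $|V_{j+1}|>\frac34|V_j|$ has probability at most $2/3$. The probability that some $P_\pi$ has $\lambda$ successive $V_j$-vertices, all outside $V_{j+1}$, is at most $n^32^{-\lambda}\le1/4$. Fix an outcome in which neither event occurs.

Cut each $P_\pi$ at its vertices in $V_{j+1}$. Each piece has fewer than $\lambda$ vertices of $V_j\setminus V_{j+1}$. If $P_\pi$ has at most one vertex in $V_{j+1}$, it already satisfies the new invariant, and we set it aside. Otherwise it consists of a prefix, a suffix, and \emph{segments} whose endpoints lie in $V_{j+1}$.

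The endpoint pairs of the segments are the \emph{own links} of $\pi$. They form a route $R_\pi$. By the invariant, any $t$ segments of $P_\pi$ have at most $t\lambda+jc$ edges in total.

To \emph{buy} an own link with segment $(u_0,\dots,u_r)$, add the links $(u_0,u_2),\dots,(u_0,u_r)$ to $H$, omitting those already in $G\cup H$. The vertex $u_{i-1}$ is a witness for $(u_0,u_i)$, so $H$ stays certified. This costs fewer than $r$ edges, and afterwards the bought link is an edge of $G\cup H$.

\paragraph{Buying links.}
We now modify the routes $R_\pi$. At all times, $R_\pi$ consists of own links of $\pi$ and of links bought in this phase. Its \emph{deficit} is the number of its links that have not been bought.

Consider $M=n,n/2,n/4,\dots$ as long as $M\ge16D$. When we reach $M$, all deficits are at most $M$. While some deficit exceeds $M/2$, do the following.
\begin{enumerate}
\item Apply \cref{lem:sample} to the family of routes with deficit above $M/2$.
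\item Buy all unbought links on the routes that the lemma selects.
\item Replace at least half of the routes in the family by the routes that the lemma provides. These have deficit at most $M/2$.
\end{enumerate}
There are at most $n^2$ routes, so each value of $M$ needs $O(\log n)$ repetitions. Since $M\ge16D$, one repetition adds at most
\[
\frac{16K}M\,(M\lambda+Jc)=O(K\log^2n)
\]
edges. Summing over repetitions, values of $M$ and phases gives $|H|=O(K\log^5n)$.

\paragraph{Restoring the invariant.}
At the end, all deficits are below $16D$. The new $P_\pi$ consists of the old prefix, then $R_\pi$ with each unbought link replaced by its segment, then the old suffix. Bought links have both endpoints in $V_{j+1}$. So every vertex of the new $P_\pi$ outside $V_{j+1}$ lies on one of at most $16D+2$ pieces of the old $P_\pi$. These pieces contain at most $jc$ vertices outside $V_j$, and at most $(16D+2)\lambda=c$ vertices of $V_j\setminus V_{j+1}$.
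\end{proof}

\subsection{From Tripods to Reachability Preservers}
\label{sec:rp}

By \cref{lem:extract} with $\Delta=3$, \cref{thm:rp} follows from the next lemma. The idea of ordering lines by where they cross a random base line comes from the upper bounds in \cite{BHT23}. We use three base lines at once.

\begin{lemma}
\label{lem:fans}
If a bridge-free system has $p$ lines and $N$ points, each on exactly three lines, then $N\le12\,p^{401/201}$.
\end{lemma}

\begin{proof}
We may assume $N\ge4p$. Let $\tau=\lceil N/(2p)\rceil$. Call a point \emph{late} if it has at least $\tau$ predecessors on each of its lines. At most $p\tau\le3N/4$ points are not late. For each point $v$, number its lines $\ell_1(v),\ell_2(v),\ell_3(v)$ arbitrarily.

For a line $b$, let $\cF(b)$ be the set of the other lines that meet $b$, so that $|\cF(b)|=2\cdot\#b$. For $\ell\in\cF(b)$, let $a(\ell)$ be the point where $\ell$ meets $b$. Order $\cF(b)$ by the position of $a(\ell)$ on $b$, breaking ties arbitrarily. Say that $v$ \emph{hangs from $b$ via $\ell$} if $\ell\in\cF(b)$, $v\in\ell$ and $a(\ell)\prec v$. We claim:
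\begin{equation}
\label{eq:fan}
\text{if $u\preceq v$ hang from $b$ via different lines $\ell,\ell'$ respectively, then $\ell<\ell'$.}
\end{equation}
Otherwise $a(\ell')\preceq a(\ell)\prec u\preceq v$. By \eqref{eq:convex}, the line $\ell'$ would then contain the two points $a(\ell)$ and $u$ of $\ell$, which is impossible.

Choose lines $b_1,b_2,b_3$ independently and uniformly. A point $v$ \emph{survives} if it hangs from $b_i$ via $\ell_i(v)$ for each $i$. If $v$ is late, its predecessors on $\ell_i(v)$ lie on at least $2\tau\ge N/p$ other lines, and each of them is a suitable choice for $b_i$. So the expected number of survivors is at least $\frac N4(N/p^2)^3$.

Map each survivor $v$ to the triple $(\ell_1(v),\ell_2(v),\ell_3(v))\in\cF(b_1)\times\cF(b_2)\times\cF(b_3)$. Suppose two distinct survivors have $\ell_i(u)=\ell_i(v)$, say with $u\prec v$. For $j\ne i$ we have $\ell_j(u)\ne\ell_j(v)$, since otherwise $\ell_i(v)$ and $\ell_j(v)$ would share two points. By \eqref{eq:fan}, $\ell_j(u)<\ell_j(v)$. So the map is injective and its image is $2$-comparable.

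By \cref{thm:tripod}, there are at most $\prod_i|\cF(b_i)|^{199/300}$ survivors. The three factors are independent, and $\Ex|\cF(b_i)|=6N/p$. Jensen's inequality now gives
\[
\frac N4\Big(\frac N{p^2}\Big)^3\le\Big(\frac{6N}p\Big)^{1.99}.
\]
Hence $N^{2.01}\le144\,p^{4.01}$, and the lemma follows.
\end{proof}

\subsection{A Power Saving for Tripod Packings}
\label{sec:tripod}

We now prove \cref{thm:tripod}. Put $\Lambda=300/199$. Given a probability distribution on a finite $2$-comparable set, let $X_1,X_2,X_3$ be the coordinates of a sample. We regard the distribution as defined on its support, and write $\langle f,g\rangle=\Ex[fg]$. Let $P_ig=\Ex[g\mid X_i]$, which is an orthogonal projection. Define the quadratic form
\[
\cQ(g)=\Lambda\Var g-\sum_{i=1}^3\Var(P_ig)=\sum_{i=1}^3\Ex\Var(g\mid X_i)-(3-\Lambda)\Var g .
\]
Call the distribution \emph{stable} if $\cQ(g)\ge0$ for every real function $g$. Call it \emph{$\eta$-diffuse} if every value of every coordinate has probability at most $\eta$.

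The proof has three steps. A counterexample gives a stable diffuse distribution. The order structure makes $\cQ$ small on threshold functions. Stability makes $\cQ$ large on indicators of short intervals, which are differences of thresholds.

The first step uses the standard passage from entropy inequalities of Brascamp--Lieb type to variance inequalities (see \cite{CC09,BG18}), and the lexicographic product of $2$-comparable sets (see \cite{GL21}).

\begin{lemma}
\label{lem:stable}
If \cref{thm:tripod} is false, then for every $\eta>0$ some finite $2$-comparable set carries a stable $\eta$-diffuse distribution.
\end{lemma}

\begin{proof}
Let $S$ be a counterexample, and let $\Ent$ denote Shannon entropy with natural logarithms. Choose a distribution $\mu$ on $S$ that maximizes
\[
\Phi=\Lambda\Ent(X_1,X_2,X_3)-\sum_i\Ent(X_i).
\]
The uniform distribution has $\Phi\ge\Lambda\ln|S|-\ln(N_1N_2N_3)>0$, so $\mu$ is not a point mass.

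Let $g$ have mean zero. For small $|t|$, the measure $(1+tg)\mu$ is a distribution. Its $i$-th marginal has density $1+tP_ig$ with respect to the $i$-th marginal of $\mu$. The second derivative of $\Phi$ at $t=0$ is therefore
\[
-\Lambda\|g\|^2+\sum_i\|P_ig\|^2=-\cQ(g).
\]
As $\mu$ is a maximizer, it is stable.

No coordinate is constant under $\mu$. Otherwise each of the other two would determine the sample, and every nonconstant $g$ would have $\cQ(g)=(\Lambda-2)\Var g<0$.

View $S^r$ as a set of triples of words of length $r$, with words ordered lexicographically. This set is $2$-comparable. Indeed, if two distinct elements have the same $i$-th word, look at the first position where the elements differ. There both other words differ, and in the same direction. The product distribution $\mu^r$ is $\eta$-diffuse for large $r$.

It remains to check that $\mu^r$ is stable. Its projections are $P_i^{\otimes r}$. For $Z\subseteq[r]$, let $W_Z$ be the space of functions that depend only on the positions in $Z$ and have mean zero in each of these positions. The spaces $W_Z$ form an orthogonal decomposition preserved by every $P_i^{\otimes r}$, and $W_\emptyset$ consists of the constants. So it suffices to consider $g\in W_Z$ with $Z\neq\emptyset$. Choose $z\in Z$, and let $P_i^{(z)}$ apply $P_i$ in position $z$ only. Using the stability of $\mu$ for each fixing of the other positions, we get
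\[
\sum_i\|P_i^{\otimes r}g\|^2\le\sum_i\|P_i^{(z)}g\|^2\le\Lambda\|g\|^2 .\qedhere
\]
\end{proof}

For a sample $v$ and an independent sample $v'$, define the \emph{rank} of $v$ in coordinate $j$ by
\[
F_j(v)=\Ex_{v'}\sgn\big(X_j(v)-X_j(v')\big)\in(-1,1).
\]
It has mean zero and is a strictly increasing function of $X_j$. For $s\in[-1,1]$, let $g_{j,s}$ be the indicator of the event $F_j\le s$.

\begin{lemma}
\label{lem:cuts}
For every $\eta$-diffuse distribution on a $2$-comparable set there is a $j\in[3]$ such that $\Ex_s\cQ(g_{j,s})\le\frac1{796}+\eta^2$, where $s$ is uniform in $[-1,1]$.
\end{lemma}

\begin{proof}
If $Y,Y',Y''$ are independent and identically distributed, then symmetrizing over the three variables gives
\begin{equation}
\label{eq:rank}
\Ex\big[\sgn(Y-Y')\sgn(Y-Y'')\big]=\tfrac13\big(1-\Pr[Y=Y'=Y'']\big).
\end{equation}
Hence $\frac13(1-\eta^2)\le\|F_j\|^2\le\frac13$.

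Define the rank of $v$ among the triples that share its $i$-th coordinate by
\[
U_i(v)=\Ex_{v'}\big[\sgn\big(X_j(v)-X_j(v')\big)\;\big|\;X_i(v')=X_i(v)\big],\qquad j\ne i .
\]
By $2$-comparability, both choices of $j$ give the same function. Applying \eqref{eq:rank} conditionally on $X_i$ gives $\|U_i\|^2\le\frac13$. Antisymmetry gives $P_iU_i=0$, and so $\langle U_i,F_i\rangle=0$.

The variance of an indicator is half the probability that two independent copies of it differ. Therefore
\[
\int_{-1}^1\Var g_{j,s}\,ds=\tfrac12\Ex|F_j(v)-F_j(v')|=\Ex\big[F_j(v)\sgn\big(X_j(v)-X_j(v')\big)\big]=\|F_j\|^2 .
\]
The same computation conditionally on $X_i$ gives $\int_{-1}^1\Ex\Var(g_{j,s}\mid X_i)\,ds=\langle F_j,U_i\rangle$ for $i\ne j$. For $i=j$ this integral is zero. With $T=F_1+F_2+F_3$, we obtain
\[
\sum_j\int_{-1}^1\cQ(g_{j,s})\,ds=\sum_i\big\langle U_i,\,T-\tfrac32F_i\big\rangle-(3-\Lambda)\sum_j\|F_j\|^2 .
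\]
Here $\langle U_i,F_i\rangle=0$ allowed us to write $\frac32F_i$ in place of $F_i$. With this coefficient the terms in $\|T\|^2$ cancel:
\[
\sum_i\big\|T-\tfrac32F_i\big\|^2=3\|T\|^2-3\|T\|^2+\tfrac94\sum_i\|F_i\|^2\le\tfrac94 .
\]
Since $\sum_i\|U_i\|^2\le1$, the Cauchy--Schwarz inequality gives
\[
\sum_j\int_{-1}^1\cQ(g_{j,s})\,ds\le\tfrac32-(3-\Lambda)(1-\eta^2)\le\tfrac3{398}+\tfrac32\eta^2 .
\]
Dividing by $6$ gives the average over $j$ and $s$.
\end{proof}

\begin{lemma}
\label{lem:intervals}
For a stable distribution, let $h$ be a $\{0,1\}$-valued function of a single coordinate, with mean $t$. Then $\cQ(h)\ge0.209\,t(1-t)-1.84\,t^2$.
\end{lemma}

\begin{proof}
Let $u_i$ be a mean-zero function of $X_i$ for each $i$, and let $u=u_1+u_2+u_3$. By Cauchy--Schwarz and stability,
\[
\|u\|^2=\sum_i\langle P_iu,u_i\rangle\le\sqrt\Lambda\,\|u\|\Big(\sum_i\|u_i\|^2\Big)^{1/2}.
\]
Hence
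\begin{equation}
\label{eq:dual}
\|u_1+u_2+u_3\|^2\le\Lambda\sum_i\|u_i\|^2 .
\end{equation}

Say that $h$ is a function of $X_1$. Put $a=P_2h-t$ and $b=P_3h-t$. Also put $w=\|a\|^2+\|b\|^2$, $\sigma=t(1-t)$ and $\rho=\Lambda-1$. Then $\cQ(h)=\rho\sigma-w$.

Since $P_2h$ and $P_3h$ are nonnegative, $\langle a,b\rangle\ge-t^2$. Moreover, $\langle h-t,a+b\rangle=w$. Applying \eqref{eq:dual} to the functions $h-t$, $\frac54a$ and $\frac54b$ gives
\[
\sigma+\tfrac52w+\tfrac{25}{16}(w-2t^2)\le\Lambda\big(\sigma+\tfrac{25}{16}w\big),
\qquad\text{that is,}\qquad
\big(\tfrac52-\tfrac{25}{16}\rho\big)w\le\rho\sigma+\tfrac{25}8t^2 .
\]
As $\rho=101/199$, we have $\rho>0.507$ and $\frac52-\frac{25}{16}\rho>1.706$. Therefore
\[
\cQ(h)\ge0.507\Big(1-\frac1{1.706}\Big)\sigma-\frac{3.125}{1.706}\,t^2\ge0.209\,\sigma-1.84\,t^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of \cref{thm:tripod}]
Suppose the theorem is false. Take a stable $\eta$-diffuse distribution from \cref{lem:stable}, and the coordinate $j$ from \cref{lem:cuts}.

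Regard $(-1,1]$ as a circle of length $2$. Let $s$ be a uniform point on it, and let $s'=s+\frac1{10}$ on the circle. Let $h_s$ be the indicator that $F_j$ lies in the arc $(s,s']$. Then $h_s$ differs from $g_{j,s'}-g_{j,s}$ by a constant. The form $\cQ$ is nonnegative and is unchanged by adding constants, so
\[
\cQ(h_s)\le2\cQ(g_{j,s})+2\cQ(g_{j,s'}).
\]
Both $s$ and $s'$ are uniform. By \cref{lem:cuts}, some $s$ satisfies
\[
\cQ(h_s)\le\tfrac1{199}+4\eta^2<0.0051+4\eta^2 .
\]

Next we estimate the mean of $h_s$. Partition $[0,1]$ into consecutive intervals, one for each value of $X_j$, whose lengths are the probabilities of these values. Then $(F_j+1)/2$ is the midpoint of the interval of $X_j$. So the mean of $g_{j,s}$ is within $\eta/2$ of $(s+1)/2$, and the mean of $h_s$ is within $\eta$ of $1/20$. By \cref{lem:intervals},
\[
\cQ(h_s)\ge0.209\cdot\tfrac{19}{400}-\tfrac{1.84}{400}-O(\eta)\ge0.0053-O(\eta).
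\]
For small $\eta$ the two bounds on $\cQ(h_s)$ contradict each other.
\end{proof}

\appendix

\section{Deferred Proofs}

\subsection{Proof of Lemma~\ref{lem:extract}}
\label{app:extract}

\begin{proof}
Take a DAG and at most $p$ demand pairs whose smallest preserver $R$ has $\RP(n,p)$ edges. By minimality, for each edge of $R$ there is a pair all of whose paths in $R$ use that edge. Choose one such pair as the \emph{owner} of the edge. A path enters each vertex at most once, so edges with the same head have different owners.

Divide the edges entering each vertex into groups of $\Delta$, discarding at most $\Delta-1$ edges per vertex. This gives at least $N$ groups. Keep $N$ of them as the points, and let $h(x)$ be the common head of the edges in the point $x$.

For each pair $\pi$, fix a path $R_\pi$ in $R$ between its endpoints. The line of $\pi$ consists of the points that contain an edge owned by $\pi$, ordered along $R_\pi$. Discard empty lines. Each point lies on exactly $\Delta$ lines.

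If $y$ directly follows $x$ on the line of $\pi$, then $R$ has a path from $h(x)$ to $h(y)$ whose last edge is the edge of $y$ owned by $\pi$. In particular, the graph of the system is acyclic.

We claim that if $x$ comes before $y$ on a line $\ell$, then no path from $x$ to $y$ in this graph ends with a step along another line. Let $\pi$ be the pair of $\ell$, and let $e$ be its edge in $y$. Such a path would give a path in $R$ from $h(x)$ to $h(y)$ whose last edge is not $e$. As $R$ is acyclic, this path avoids $e$ altogether. Substituting it into $R_\pi$ gives a path for $\pi$ that avoids $e$, although $\pi$ owns $e$. This proves the claim.

The claim shows that two lines cannot share two points, as we could travel between these points along the second line. Finally, suppose there is a path between the endpoints of $\ell$ other than $\ell$. Follow it backwards from the end to its last edge that is not an edge of $\ell$. This edge enters a point $y$ of $\ell$, and by acyclicity $y$ is not the first point of $\ell$. This contradicts the claim with $x$ the first point of $\ell$.
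\end{proof}

\subsection{Proof of Theorem~\ref{thm:equiv}}

\begin{proof}
Statement (a) implies (b) by \cref{lem:reduction}, and (b) trivially implies (c).

Assume (c), fix $\epsilon>0$, and let $n$ be large. Put $k=\lceil n^{\epsilon/13}\rceil$, $\Delta=k^{12}$ and $p_0=\lceil n^{1-\delta}\rceil$. We claim that $\RP(n,p_0)<2\Delta n$.

Otherwise, \cref{lem:extract} gives a bridge-free system with $n$ points, at most $p_0$ lines and $I=nk^{12}$ incidences. Its product with $\Gamma$ has $n'=\Theta(nk^{11})$ vertices and $O(nk^{12})$ edges. Apply (c) to this DAG with a constant $\epsilon'>0$ so small that $(n')^{\epsilon'}\le\sqrt k$. We get a certified shortcut of size $O(nk^{12.5})$ and diameter $D=O(n^\delta k^{11.5})$.

By \cref{lem:product} and \eqref{eq:product}, the size of this shortcut is at least
\[
2kI-p_0D=2nk^{13}-O(nk^{11.5}).
\]
This is a contradiction for large $n$, and the claim follows.

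Splitting the demand pairs into groups of size at most $p_0$ now gives
\[
\RP(n,p)\le2\Delta n\lceil p/p_0\rceil\le2\Delta\,(n+p\,n^\delta).
\]
Since $2\Delta\le n^\epsilon$ for large $n$, this is (a).
\end{proof}

\end{document}
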